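\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ecal}{\mathcal{E}}

\begin{document}

\title{Least fractional energy for circle maps\\ of prescribed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $W^{1/p,p}$ energy of a map from the circle to itself is M\"obius
invariant, so the degree can be lost along a minimising sequence. We prove
that the least energy in degree one is nevertheless attained for every
$1<p<\infty$. This answers a question of Mironescu and of Brezis and
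Mironescu. For $1<p\le 6$ we determine the least energy in every degree, and
show that Blaschke products attain it. Both conclusions were known for $p<4$.
For $p\ge 10$ we obtain upper and lower bounds, proportional to $3^{p/2}$ and
to the degree, whose ratio is less than five. The lower bounds come from
counting wrapping numbers without cancellation.
\end{abstract}

\section{Introduction}\label{sec:intro}

A planar director field, or the phase of a superconductor, defines a
circle-valued map on the boundary of a sample. The degree of this map records
the net number of vortices inside. When the boundary values are allowed to vary
and only their degree is prescribed, one wants to know how much energy the
degree costs, and whether some configuration realises that cost.

A basic model for these questions is the energy
\begin{equation}\label{eq:E}
 E_p(u)=\int_{S^1}\int_{S^1}\frac{|u(x)-u(y)|^p}{|x-y|^2}\,dx\,dy,
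 \qquad 1<p<\infty,
\end{equation}
of a map $u:S^1\to S^1\subset\C$. Maps of finite energy need not be continuous,
but they have a degree \cite{BN}, which is bounded by a multiple of the energy
\cite{BBM}. Let $\sigma_p(d)$ be the infimum of $E_p$ in degree $d$. Since
$E_p$ is M\"obius invariant, a minimising sequence can concentrate at a point
and change its degree in the limit. Mironescu \cite{Mi} and Brezis and
Mironescu \cite{BM} asked whether $\sigma_p(1)$ is attained. A companion
question is whether the identity, and more generally the Blaschke products, are
minimisers; see \cite{BM} and Brezis's list of open problems \cite{Br}.

For $p=2$ both answers are classical and positive. Mironescu \cite{Mi} and
Mazowiecka and Schikorra \cite{MS} analysed the loss of compactness and obtained
minimisers of degree one for $p$ close to $2$. Kostrzewa and Mazowiecka
\cite{KM} extended this to $1.13924\ldots\le p\le2$. The strongest result known
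to us is that of Martino, Mazowiecka and Schikorra \cite{MMS}: for $1<p<4$ the
minimisers in each degree are the Blaschke products and their conjugates. A
different approach is needed for large $p$, because the identity is not even a
local minimiser when $p>8$.

Here we settle the first question. We show that \emph{$\sigma_p(1)$ is attained
for every $1<p<\infty$}, and that all minimising sequences are compact modulo
M\"obius transformations (Theorem~\ref{thm:exist}). We also answer the second
question in a larger range: \emph{$\sigma_p(d)=|d|\,E_p(\id)$ for all $d$ when
$1<p\le6$} (Theorem~\ref{thm:conformal}). The proofs do not use the results
of \cite{Mi,MS,KM,MMS}.

The method shares one step with the work of Majumdar, Robbins and Zyskin \cite{MRZ} on
nematic liquid crystals in a prism. They bound the energy density by a Jacobian
and then count preimages separately over each part of the target. The resulting
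bound involves the absolute values of local degrees, called wrapping numbers,
so that regions of opposite orientation cannot cancel. The energy \eqref{eq:E}
has no local density. We make a simpler count of preimages for two extensions of $u$ to the disc.
One is piecewise affine on a random triangulation. The other takes values in a
spacelike surface in Minkowski space.

Section~\ref{sec:degree} fixes notation and introduces the wrapping numbers.
Section~\ref{sec:lower} gives a lower bound valid for all $p$.
Section~\ref{sec:conformal} gives the sharp bound for $p\le6$. In
Section~\ref{sec:upper} we construct configurations of low energy for large
$p$, and in Section~\ref{sec:exist} we compare the bounds to obtain minimisers.
Section~\ref{sec:discussion} describes what remains open. A computation needed
in Section~\ref{sec:conformal} is deferred to Appendix~\ref{sec:weight}.

\section{Degree and wrapping numbers}\label{sec:degree}

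In \eqref{eq:E}, $dx$ is arclength and $|x-y|$ is the distance in $\C$. Let
$W_p=W^{1/p,p}(S^1;S^1)$ be the set of measurable maps $S^1\to S^1$ of finite
energy, with the topology given by the norm $\|u\|_{L^p}+E_p(u)^{1/p}$. We use
the following standard facts \cite{BN,BM}.
\begin{itemize}
\item[(i)] Smooth maps are dense in $W_p$, and the degree extends continuously
to $W_p$. If $u,v\in W_p$, then $u\bar v\in W_p$ and
$\deg(u\bar v)=\deg u-\deg v$.
\item[(ii)] If $u\in W_p$ has nonzero degree, its harmonic extension vanishes
at some point of the open unit disc $\D$.
\item[(iii)] A sequence in $W_p$ of bounded energy has a subsequence which
converges almost everywhere to a map in $W_p$.
\end{itemize}
By (i), it suffices to prove lower bounds for smooth maps. Complex conjugation
gives $\sigma_p(-d)=\sigma_p(d)$.

The measure $|x-y|^{-2}dx\,dy$ is invariant under the M\"obius maps
\[
 m_w(z)=\frac{z-w}{1-\bar wz},\qquad w\in\D.
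\]
It keeps the same form when $S^1$ is identified with $\R\cup\{\infty\}$ by a
Cayley transform. For $k\ge1$ we have
$\sum_{\zeta^k=1}|x-\zeta y|^{-2}=k^2|x^k-y^k|^{-2}$. Hence $z\mapsto u(z^k)$
has energy $kE_p(u)$, and
\begin{equation}\label{eq:subadd}
 \sigma_p(d)\le|d|\,\sigma_p(1)\le|d|\,E_p(\id),\qquad
 E_p(\id)=2\pi\int_0^{2\pi}\Bigl(2\sin\frac s2\Bigr)^{p-2}ds.
\end{equation}

Let $G:\overline\D\to\C$ be smooth. The \emph{wrapping number} $w(s)$ at a
regular value $s\notin G(S^1)$ is the number of preimages of $s$, counted with
the sign of $\det\nabla G$. It equals the winding number of $G|_{S^1}$ about
$s$. There are at least $|w(s)|$ preimages, so the area formula gives
\begin{equation}\label{eq:area}
 \int_\D g(G)\,|\det\nabla G|\ \ge\ \int_\C g(s)\,|w(s)|\,d^2s
 \qquad\text{for } g\ge0.
\end{equation}

There is a discrete counterpart. For $a,b\in S^1$ with $b\ne-a$, let
$\theta(a,b)\in(-\pi,\pi)$ be given by $b=ae^{i\theta(a,b)}$. Consider an
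oriented polygon whose vertices are labelled by points of $S^1$, no two of them
antipodal. Its wrapping number is $1/2\pi$ times the sum of $\theta$ over its
sides. This is the winding number of the image polygon about the origin. Put
\begin{equation}\label{eq:mp}
 M_p=\min\Bigl\{\sum_{i=1}^3\Bigl(2\sin\frac{s_i}2\Bigr)^p\ :\
 0\le s_i\le\pi,\ s_1+s_2+s_3=2\pi\Bigr\}.
\end{equation}

\begin{prop}\label{prop:polygon}
Triangulate a labelled polygon of wrapping number $d$ by diagonals. The sum of
$|a-b|^p$ over all sides and diagonals, where $a$ and $b$ are the labels of the
endpoints, is at least $M_p|d|$.
\end{prop}

\begin{proof}
We may suppose that $d>0$. Each triangle has wrapping number $-1$, $0$ or $1$.
These numbers add up to $d$, because $\theta$ is antisymmetric. So at least $d$
triangles have wrapping number $1$. In such a triangle the three values of
$\theta$ add up to $2\pi$, and therefore all lie in $(0,\pi)$. Adjacent
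triangles traverse their common edge in opposite directions. It follows that no
two triangles of wrapping number $1$ share an edge. The edges of each
contribute at least $M_p$.
\end{proof}

\section{Lower bound for the energy}\label{sec:lower}

To pass from polygons to the energy we average over translated and dilated
dyadic grids. Such averages are familiar in harmonic analysis \cite{GJ,Pe}.

\begin{thm}\label{thm:lower}
For $1<p<\infty$ and $d\in\Z$,
\begin{equation}\label{eq:lower}
 \sigma_p(d)\ \ge\ (2\log2)\,M_p\,|d|.
\end{equation}
\end{thm}

\begin{proof}
Let $u$ be smooth of degree $d$, regarded as a map on $\R\cup\{\infty\}$, and
let $\Phi(x,h)=|u(x+h)-u(x)|^p$. Then
\[
 E_p(u)=2\int_0^\infty\frac{dh}{h^2}\int_\R\Phi(x,h)\,dx.
\]
For an integer $n\ge1$, $\lambda\in[1,2]$ and $t\in[0,1]$, put
\[
 S(\lambda,t)=\sum_{j=-n}^n\ \sum_{k\in\Z}
 \Phi\bigl(\lambda(2^nt+2^jk),\,\lambda2^j\bigr).
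\]
This is a sum over the intervals of $2n+1$ nested dyadic grids. The integral
over $t$ of the inner sum is $h^{-1}\int_\R\Phi(x,h)\,dx$, where
$h=\lambda2^j$. Therefore
\begin{equation}\label{eq:average}
 \int_1^2\frac{d\lambda}\lambda\int_0^1S(\lambda,t)\,dt
 =\int_{2^{-n}}^{2^{n+1}}\frac{dh}{h^2}\int_\R\Phi(x,h)\,dx
 \le\frac12E_p(u).
\end{equation}

Choose $R$ so that $|u(x)-u(\infty)|<1/2$ for $|x|\ge R$. Take $n$ so large
that $|u(x)-u(y)|<1$ whenever $|x-y|\le2^{1-n}$. For each $\lambda$, and all
$t$ outside a set of measure at most $2^{1-n}R$, a single interval $I$ of the
coarsest grid contains $[-R,R]$.

Fix such a pair $(\lambda,t)$. The points of the finest grid in $I$, together
with the edge joining the endpoints of $I$, form a polygon. The dyadic
subintervals of $I$ are the sides and diagonals of a triangulation of it. Label
each vertex $x$ by $u(x)$. By the choice of $R$ and $n$, the value of $\theta$
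on each side is the increment of $\arg u$ along the corresponding arc of
$\R\cup\{\infty\}$. So the wrapping number is $d$, and
Proposition~\ref{prop:polygon} gives
\[
 S(\lambda,t)\ge M_p|d|.
\]
If some labels are antipodal, we first perturb them slightly, which leaves the
wrapping number of the boundary unchanged, and then pass to the limit.
Substituting in \eqref{eq:average} gives
$\frac12E_p(u)\ge(1-2^{1-n}R)(\log2)M_p|d|$. Now let $n\to\infty$.
\end{proof}

For large $p$ the minimum in \eqref{eq:mp} is given by the equilateral
triangle. The role of its side length $\sqrt3$ in degree estimates was
discovered by Nguyen \cite{Ng}.

\begin{prop}\label{prop:mp}
We have $M_p\ge3\,(8/3)^{p/2}$ for $p\ge2$, and $M_p=3\cdot3^{p/2}$ for
$p\ge10$.
\end{prop}

\begin{proof}
By the power mean inequality, $(M_p/3)^{1/p}$ is nondecreasing in $p$. The
equilateral triangle shows that it is at most $\sqrt3$. So it is enough to
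prove $M_2\ge8$ and $M_{10}\ge3^6$. The first follows from
\[
 \sum_i4\sin^2(s_i/2)=8+8\prod_i\cos(s_i/2).
\]
For the second, let $f(s)=(2\sin(s/2))^{10}$. Its second derivative has the
sign of $9-10\sin^2(s/2)$. Thus $f$ is convex on $[0,s_0]$ and concave on
$[s_0,\pi]$, for some $s_0>2\pi/3$. The tangent line at $2\pi/3$ is
\[
 \ell(s)=3^5\Bigl(1+\frac5{\sqrt3}\Bigl(s-\frac{2\pi}3\Bigr)\Bigr),
\]
and $\ell(\pi)<978<f(\pi)$. Hence $f\ge\ell$ on $[0,\pi]$, and
$\sum f(s_i)\ge\sum\ell(s_i)=3^6$.
\end{proof}

\section{Conformal and anticonformal minimisers}\label{sec:conformal}

For a smooth function $g:S^1\to\C$ with harmonic extension $g^*$, Douglas's
formula reads
\begin{equation}\label{eq:douglas}
 E_2(g)=2\pi\int_\D|\nabla g^*|^2.
\end{equation}
In particular $E_2(u)=4\pi^2|\deg u|$ if $u$ is a finite Blaschke product or
the conjugate of one, since $u^*$ is then conformal or anticonformal.

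Fix a smooth map $u:S^1\to S^1$ of degree $d$. We use the known device of
comparing $u$ with its powers, and put
\[
 N_k=E_2(u^k)-4\pi^2k|d|.
\]
Since $|a^k-b^k|\le k|a-b|$ on $S^1$, we have $N_k=O(k^2)$. The identity
$|a-b|^6=15|a-b|^2-6|a^2-b^2|^2+|a^3-b^3|^2$ gives
\begin{equation}\label{eq:six}
 E_6(u)-|d|E_6(\id)=15N_1-6N_2+N_3.
\end{equation}
The difficulty is the negative coefficient. We shall treat terms of this sign
as the energy of a time coordinate.

For distinct $\alpha,\beta\in(-2,2)$, define real numbers $\eta_j$ by
\begin{equation}\label{eq:P}
 P(z)=(1-\alpha z+z^2)(1-\beta z+z^2),\qquad
 \frac1{P(z)}=\sum_{j\ge0}\eta_jz^j,
\end{equation}
and put $\eta_{-1}=\eta_{-2}=0$. The roots of $P$ are four distinct points
$z_l=e^{i\theta_l}$, which we number in cyclic order. It follows that
$|\eta_j|\le\binom{j+3}3$.

\begin{prop}\label{prop:surface}
For $0<r<1$,
\begin{equation}\label{eq:surface}
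 \sum_{k\ge1}\frac{\eta_{k-1}^2-2\eta_{k-2}^2+\eta_{k-3}^2}{k^2}\,
 r^{2k}N_k\ \ge\ 0.
\end{equation}
\end{prop}

\begin{proof}
Give $\C\times\R$ the Minkowski form $|X|^2-\tau^2$, with associated bilinear
form $\langle\cdot,\cdot\rangle$. Define a harmonic map $Y$ on $\D$ by
\begin{equation}\label{eq:Y}
 Y=(X,\tau)=(\phi_0+\overline{\phi_2},\ 2\Re\phi_1),\qquad
 \phi_j(z)=\int_0^z\frac{\zeta^j\,d\zeta}{P(\zeta)}.
\end{equation}
A direct calculation gives
\begin{equation}\label{eq:metric}
 |dX|^2-d\tau^2=\frac{(1-|z|^2)^2}{|P(z)|^2}\,|dz|^2.
\end{equation}
So $Y$ is a conformal spacelike immersion. It is one of the classical maximal
surfaces of Scherk type, which are given by Poisson integrals of step functions
(compare \cite{Du}). We first check that it is a graph over a convex domain.

Write $P(e^{i\theta})=e^{2i\theta}R(\theta)$, where
$R=(2\cos\theta-\alpha)(2\cos\theta-\beta)$. Then
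$P'(z_l)=-iz_lR'(\theta_l)$, and partial fractions give
\[
 Y(z)=-\frac1\pi\sum_{l=1}^4e_l\arg(1-z/z_l),\qquad
 e_l=\frac{2\pi}{R'(\theta_l)}\,(\bar z_l,1).
\]
We have $\sum e_l=0$, because the residues of $z^j/P$ add up to zero for
$j\le2$. Hence $Y$ is the Poisson integral of a step function whose jump at
$z_l$ is $e_l$. The four values of the step function are the vertices of a
quadrilateral with null edges $e_l$. The signs of $R'(\theta_l)$ alternate, so
$\langle e_l,e_{l+1}\rangle>0$. The diagonals $e_1+e_2$ and $e_2+e_3$ are
therefore spacelike. They are also orthogonal, since
\[
 2\langle e_1+e_2,e_2+e_3\rangle=\langle e_1+e_2+e_3,e_1+e_2+e_3\rangle
 =\langle e_4,e_4\rangle=0.
\]
Apply a Lorentz transformation which puts both diagonal vectors in the plane
$\tau=0$, and denote the new components of $Y$ again by $(X,\tau)$. All four
edges now have the same height, and so have projections of the same length. The
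quadrilateral thus projects to the boundary of an open rhombus $D\subset\C$.

The point $X(z)$ is a combination of the vertices of $D$ with positive weights,
given by harmonic measure. As $z$ approaches a point of $S^1$, all the weights
tend to zero except possibly those of two adjacent vertices. So $X:\D\to D$ is
proper. It is a local diffeomorphism by \eqref{eq:metric}, and hence a
diffeomorphism. Consequently $\tau=f\circ X$, where $f$ is smooth on $D$ and
$|\nabla f|<1$.

Now consider the Lorentz invariant quantity
\[
 \Ecal(u)=E_2\bigl(X(ru)\bigr)-E_2\bigl(\tau(ru)\bigr).
\]
Let $G$ be the harmonic extension of $X(ru)$. As $D$ is convex, $G$ takes
values in a compact subset of $D$. The function $f\circ G$ extends $\tau(ru)$,
so its Dirichlet integral is at least that of the harmonic extension. Let
$g=(1-|\nabla f|^2)^{1/2}$, the area density of the metric $|dX|^2-df^2$ on
$D$. By \eqref{eq:douglas} and the arithmetic--geometric mean inequality,
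\begin{equation}\label{eq:chain}
 \frac{\Ecal(u)}{2\pi}\ \ge\ \int_\D\bigl(|\nabla G|^2-|\nabla(f\circ G)|^2\bigr)
 \ \ge\ 2\int_\D g(G)\,|\det\nabla G|.
\end{equation}
The wrapping number of $G$ is $\pm d$ on $X(r\D)$. By \eqref{eq:area}, the
right side of \eqref{eq:chain} is at least $2|d|\int_{X(r\D)}g$. For $u=\id$
every step is an equality: $G(z)=X(rz)$ is injective, $f\circ G$ is harmonic,
and \eqref{eq:metric} holds. Thus
\begin{equation}\label{eq:Ecal}
 \Ecal(u)\ge|d|\,\Ecal(\id).
\end{equation}

Finally, apply \eqref{eq:Ecal} to $e^{i\gamma}u$ and average over $\gamma$. We
may compute in the original frame \eqref{eq:Y}, where
$\phi_j=\sum_{k\ge1}\eta_{k-1-j}z^k/k$. By Parseval's identity, the average of
$\Ecal(e^{i\gamma}u)$ is
\[
 \sum_{k\ge1}\frac{\eta_{k-1}^2+\eta_{k-3}^2-2\eta_{k-2}^2}{k^2}\,
 r^{2k}E_2(u^k).
\]
The same formula with $u=\id$ gives $\Ecal(\id)$. This proves
\eqref{eq:surface}.
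\end{proof}

\begin{prop}\label{prop:six}
We have $E_6(u)\ge|d|\,E_6(\id)$.
\end{prop}

\begin{proof}
Appendix~\ref{sec:weight} exhibits a positive measure $\rho$ with bounded
density on the square $-2<\alpha,\beta<2$ such that
\begin{equation}\label{eq:moments}
 \int\eta_0^2\,d\rho=5,\qquad\int\eta_j^2\,d\rho=2\quad(j\ge1).
\end{equation}
The series \eqref{eq:surface} converges uniformly in $(\alpha,\beta)$, so we
may integrate it term by term. The terms with $k\ge4$ vanish, and we obtain
$5r^2N_1-2r^4N_2+\frac13r^6N_3\ge0$. Let $r\to1$ and use \eqref{eq:six}.
\end{proof}

The smaller exponents follow by composing $u$ with M\"obius maps of the target.

\begin{thm}\label{thm:conformal}
For $1<p\le6$ and $d\in\Z$,
\[
 \sigma_p(d)=|d|\,E_p(\id).
\]
The minimum is attained by the Blaschke products of degree $|d|$ if $d\ge0$,
and by their conjugates if $d<0$.
\end{thm}

\begin{proof}
Let $u$ be smooth of degree $d$. For a function $K(q)$ on $[0,4]$ write
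\[
 \Fcal[K]=\int_{S^1}\int_{S^1}
 \frac{K(|u(x)-u(y)|^2)-|d|\,K(|x-y|^2)}{|x-y|^2}\,dx\,dy.
\]
We must show that $\Fcal[q^{p/2}]\ge0$. For $w\in\D$ put
\[
 F_j(w)=E_{2j}(m_w\circ u)-|d|\,E_{2j}(m_w),\qquad j=1,2,3.
\]
Then $F_j(0)=\Fcal[q^j]$. Since $E_6(m_w)=E_6(\id)$,
Proposition~\ref{prop:six} gives $F_3\ge0$ on $\D$.

Give $\D$ the hyperbolic metric of curvature $-1$, with Laplacian $\Delta$.
For distinct $a,b\in S^1$ let $\kappa(w)=|m_w(a)-m_w(b)|^2$. Then
$\kappa=4\sech^2t$, where $t$ is the signed distance from $w$ to the geodesic
joining $a$ and $b$. On functions of $t$ we have
$\Delta=\partial_t^2+\tanh t\,\partial_t$. This gives
$(2-\Delta)\kappa=\kappa^2$ and $(12-\Delta)\kappa^2=4\kappa^3$. The
derivatives of $\kappa$ are $O(|a-b|^2)$, locally uniformly in $w$, so we may
differentiate under the integral. Hence
\begin{equation}\label{eq:pde}
 (2-\Delta)F_1=F_2,\qquad(12-\Delta)F_2=4F_3\ge0.
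\end{equation}

Let $\bar F_j$ be the mean of $F_j$ over the circle of radius $|w|$, regarded
as a function of $c=(1+|w|^2)/(1-|w|^2)\ge1$. On such functions
$\Delta=\partial_c(c^2-1)\partial_c$. Expanding $m_w$ in a power series, we
find that the circular mean of $\kappa$ is
\[
 (1-|w|^2)^2\sum_{k\ge1}|w|^{2k-2}|a^k-b^k|^2=\frac{c\,q}{1+\lambda q},
 \qquad q=|a-b|^2,\quad\lambda=\frac{c^2-1}4.
\]
Therefore
\begin{equation}\label{eq:mean}
 \frac{\bar F_1}c=\Fcal\Bigl[\frac q{1+\lambda q}\Bigr].
\end{equation}
The Legendre polynomials $c$ and $L=(5c^3-3c)/2$ satisfy $\Delta c=2c$ and
$\Delta L=12L$. So \eqref{eq:pde} becomes
\begin{equation}\label{eq:ode}
 \bigl((c^2-1)c^2(\bar F_1/c)'\bigr)'=-c\bar F_2,\qquad
 \bigl((c^2-1)L^2(\bar F_2/L)'\bigr)'\le0.
\end{equation}
Integrating the second relation from $c=1$ gives $\bar F_2\le F_2(0)L$. Since
$\int_1^ccL\,dc=c^3(c^2-1)/2$, the first then gives
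$(\bar F_1/c)'\ge-cF_2(0)/2$. Hence
$\bar F_1/c\ge F_1(0)-\lambda F_2(0)$. By \eqref{eq:mean}, this is the case
$j=3$ of
\begin{equation}\label{eq:stieltjes}
 \Fcal\Bigl[\frac{q^j}{1+\lambda q}\Bigr]\ge0\qquad(\lambda>0).
\end{equation}

Multiply this inequality by $\lambda$ and let $\lambda\to\infty$. We get
$F_2(0)\ge0$. As this applies equally to $m_w\circ u$, we have $F_2\ge0$ on
$\D$. Now \eqref{eq:ode} gives $\bar F_1/c\le F_1(0)$, which is
\eqref{eq:stieltjes} for $j=2$. In the same way $F_1\ge0$ on $\D$, and
\eqref{eq:mean} gives \eqref{eq:stieltjes} for $j=1$.

We have dealt with $p=2,4,6$. If $j-1<p/2<j$, then
\[
 q^{p/2}=C_p\int_0^\infty\frac{q^j}{1+\lambda q}\,\lambda^{j-1-p/2}\,d\lambda
\]
with $C_p>0$. Both terms in $\Fcal[q^{p/2}]$ are finite for $p>1$, so
\eqref{eq:stieltjes} and Tonelli's theorem give $\Fcal[q^{p/2}]\ge0$.

If $u$ is a Blaschke product or the conjugate of one, so is $m_w\circ u$. Then
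$F_1$ vanishes identically, and all the inequalities above are equalities.
\end{proof}

\section{Upper bound for the energy}\label{sec:upper}

For large $p$ it is expensive for a map to take antipodal values. The proof of
Theorem~\ref{thm:lower} suggests that it should stay close to the vertices of
an equilateral triangle. We construct such a map.

Identify the domain with $\R\cup\{\infty\}$. The M\"obius map
$\psi(x)=1/(1-x)$ has order three, and cyclically permutes the arcs
$I_0=(0,1)$, $I_1=(1,\infty)$ and $I_2=(-\infty,0)$. Parametrise $I_j$ by
\[
 x=\psi^j\Bigl(\frac{e^t}{1+e^t}\Bigr),\qquad t\in\R.
\]
Let $T=\pi p/(3\sqrt3)$, and let $[t]$ be the point of $[-T,T]$ nearest to $t$.
On $I_j$ define
\begin{equation}\label{eq:up}
 u_p=\exp i\Bigl(\frac{2\pi j}3+\vartheta(t)\Bigr),\qquad
 \vartheta(t)=\frac{\sqrt3}p\,[t].
\end{equation}
As $t$ increases, $\vartheta$ goes from $-\pi/3$ to $\pi/3$. So $u_p$ is
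constant near $0$, $1$ and $\infty$, and is a Lipschitz map of the circle of
degree one.

\begin{thm}\label{thm:upper}
For $p\ge10$ we have $E_p(u_p)<20\cdot3^{p/2}$. Consequently
\begin{equation}\label{eq:two-sided}
 (6\log2)\,3^{p/2}\,|d|\ \le\ \sigma_p(d)\ \le\ 20\cdot3^{p/2}\,|d|.
\end{equation}
\end{thm}

\begin{proof}
By symmetry, $E_p(u_p)=3A+6B$, where $A$ is the contribution of
$I_0\times I_0$ and $B$ is that of $I_0\times I_1$.

On $I_0\times I_1$ put $\xi=e^t$ and $\xi'=e^{t'}$, so that $x=\xi/(1+\xi)$
and $y=1+\xi'$. Then
\[
 \frac{dx\,dy}{(x-y)^2}=\frac{d\xi\,d\xi'}{(1+\xi'+\xi\xi')^2}.
\]
The concavity of $\log\sin(s/2)$ gives
$2\sin(s/2)\le\sqrt3\exp\bigl((s-2\pi/3)/(2\sqrt3)\bigr)$ on $[0,2\pi]$. With
$s=2\pi/3+\vartheta(t')-\vartheta(t)$, this yields
\[
 |u_p(x)-u_p(y)|^p\le3^{p/2}\,e^{([t']-[t])/2}.
\]
We divide the domain of integration into four parts. The part where $t\le T$
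and $t'\ge-T$ contributes at most $3^{p/2}$ times
\[
 \int_0^\infty\!\!\int_0^\infty
 \frac{\sqrt{\xi'/\xi}\ d\xi\,d\xi'}{(1+\xi'+\xi\xi')^2}
 =\frac\pi2\int_0^\infty\frac{d\xi'}{(1+\xi')^{3/2}}=\pi.
\]
Where $t\le T$ and $t'<-T$, we bound the denominator below by $1$. Where $t>T$
and $t'\ge-T$, we bound it below by $(\xi\xi')^2$. These two parts contribute
at most $3^{p/2}$ times
\[
 e^{-T/2}\int_0^{e^T}\frac{d\xi}{\sqrt\xi}\int_0^{e^{-T}}d\xi'
 +e^{-T/2}\int_{e^T}^\infty\frac{d\xi}{\xi^2}
 \int_{e^{-T}}^\infty\frac{d\xi'}{\xi'^{\,3/2}}=4e^{-T}.
\]
On the remaining part $u_p(x)=u_p(y)$. Thus $B\le(\pi+4e^{-T})3^{p/2}$.

On $I_0\times I_0$, with $t'=t+h$, the measure is $dt\,dh/(4\sinh^2(h/2))$.
Moreover,
\[
 |\vartheta(t+h)-\vartheta(t)|\le\frac{\sqrt3\,|h|}p,\qquad
 \int_\R|\vartheta(t+h)-\vartheta(t)|\,dt=\frac{2\pi}3|h|.
\]
It follows that
\[
 A\le\frac{4\pi}3\Bigl(\frac{\sqrt3}p\Bigr)^{p-1}
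 \int_0^\infty\frac{h^p\,dh}{4\sinh^2(h/2)}
 =\frac{4\pi}3\Bigl(\frac{\sqrt3}p\Bigr)^{p-1}\Gamma(p+1)\,\zeta(p).
\]
Since $h^pe^{-3h/4}\le(4p/3e)^p\le(p/2)^p$, we have $\Gamma(p+1)\le4(p/2)^p$.
Also $\zeta(p)<1.01$. Hence $A\le10\,p\,2^{-p}\,3^{p/2}$.

For $p\ge10$ we have $T>6$ and $p\,2^{-p}<0.01$. Altogether,
\[
 3^{-p/2}E_p(u_p)\le6\pi+24e^{-6}+0.3<20.
\]
The bounds \eqref{eq:two-sided} follow from \eqref{eq:subadd},
Theorem~\ref{thm:lower} and Proposition~\ref{prop:mp}.
\end{proof}

\section{Existence of minimisers}\label{sec:exist}

A minimising sequence of degree one could fail to converge by splitting into
pieces of other degrees. The first splitting which is not immediately excluded
is $1=3+(-2)$. It therefore suffices to know the energy per unit degree to
within a factor of five. A comparison of this kind underlies \cite{KM}.

\begin{prop}\label{prop:five}
For every $1<p<\infty$ there is a constant $k_p>0$ such that
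\[
 \sigma_p(d)\ge k_p|d|\quad\text{for all } d,\qquad\sigma_p(1)<5k_p.
\]
\end{prop}

\begin{proof}
For $p\le6$ take $k_p=E_p(\id)$ and use Theorem~\ref{thm:conformal}. For
$p\ge10$ take $k_p=(6\log2)3^{p/2}$ and use \eqref{eq:two-sided}, noting that
$30\log2>20$.

For $6<p<10$ take $k_p=(6\log2)(8/3)^{p/2}$. The lower bound holds by
Theorem~\ref{thm:lower} and Proposition~\ref{prop:mp}. By \eqref{eq:subadd} and
H\"older's inequality, $\log E_p(\id)$ is convex in $p$. So it is enough to
check $E_p(\id)<(30\log2)(8/3)^{p/2}$ at $p=2$ and $p=10$. There we have
\[
 4\pi^2<40<80\log2,\qquad280\pi^2<2800<(30\log2)(8/3)^5.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:exist}
For every $1<p<\infty$, the infimum $\sigma_p(1)$ is attained. Moreover, if
$u_n\in W_p$ have degree one and $E_p(u_n)\to\sigma_p(1)$, then there are
$w_n\in\D$ such that a subsequence of $u_n\circ m_{w_n}$ converges in $W_p$ to
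a minimiser of degree one.
\end{thm}

\begin{proof}
By (ii), we can compose each $u_n$ with some $m_{w_n}$ so that
$\int_{S^1}u_n=0$. This changes neither the energy nor the degree. By (iii), a
subsequence converges almost everywhere to some $u\in W_p$. The limit has mean
zero and modulus one. It is therefore nonconstant, and $E_p(u)>0$.

Let $d=\deg u$ and $v_n=u_n\bar u$. Then $\deg v_n=1-d$, and $v_n\to1$ almost
everywhere. Write $\delta u(x,y)=u(x)-u(y)$, and let $\|\cdot\|$ be the $L^p$
norm for the measure $|x-y|^{-2}dx\,dy$. The Brezis--Lieb lemma \cite{BL}
states that $\|f_n\|^p-\|f_n-f\|^p\to\|f\|^p$ whenever $f_n$ is bounded in
$L^p$ and converges almost everywhere to $f$. Thus
\begin{equation}\label{eq:BL}
 E_p(u_n)=E_p(u)+\|\delta u_n-\delta u\|^p+o(1).
\end{equation}
On the other hand,
\[
 \delta u_n-\delta u=u(x)\,\delta v_n+(v_n(y)-1)\,\delta u,
\]
and the last term tends to zero in norm by dominated convergence. So
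$\|\delta u_n-\delta u\|^p=E_p(v_n)+o(1)$, and
\begin{equation}\label{eq:split}
 \sigma_p(1)\ \ge\ E_p(u)+\sigma_p(1-d)\ \ge\ \sigma_p(d)+\sigma_p(1-d).
\end{equation}

If $d=0$ or $d=2$, the first inequality in \eqref{eq:split} contradicts
$E_p(u)>0$. If $d=-1$, then \eqref{eq:split} contradicts $\sigma_p(2)>0$. If
$d\ge3$ or $d\le-2$, then $|d|+|1-d|\ge5$, and \eqref{eq:split} contradicts
Proposition~\ref{prop:five}. Hence $d=1$ and $E_p(u)=\sigma_p(1)$. By
\eqref{eq:BL}, $u_n\to u$ in $W_p$.
\end{proof}

\section{Discussion}\label{sec:discussion}

For large $p$, the minimisers of Theorem~\ref{thm:exist} are not M\"obius maps.
Indeed, \eqref{eq:two-sided} gives $\sigma_p(1)^{1/p}\to\sqrt3$ as
$p\to\infty$, whereas $E_p(\id)^{1/p}\to2$. The identity already loses
stability at $p=8$; we recall the calculation without claiming it as new. Let
$f(s)=|1-e^{is}|^p$ with $p>2$. The second derivative of $E_p$ at $\epsilon=0$
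along the family $e^{i(\theta+\epsilon\sin3\theta)}$ is
\[
 \pi\int_0^{2\pi}f''(s)\,(3+4\cos s+2\cos2s)\,ds
 =\frac{4\pi p\,(8-p)}{(p+2)(p+4)}\int_0^{2\pi}f(s)\,ds.
\]
So Theorem~\ref{thm:conformal} is false for $p>8$. We have not decided whether
it holds for $6<p\le8$, and we have not addressed the uniqueness of minimisers.

For $p>6$ and $|d|\ge2$, we do not know whether $\sigma_p(d)$ is attained. By
Theorem~\ref{thm:exist}, it would be enough to prove that
$\sigma_p(d)=|d|\,\sigma_p(1)$. A minimiser $u$ of degree one would then give
the minimisers $u(z^d)$ in all other degrees. Proposition~\ref{prop:five}
establishes this equality only up to a factor of five.

\appendix
\section{The weight for $p=6$}\label{sec:weight}

We construct the measure $\rho$ of \eqref{eq:moments}. Define polynomials $U_k$
by $\sum_kU_k(\alpha)z^k=(1-\alpha z+z^2)^{-1}$. These are rescaled Chebyshev
polynomials. They are orthonormal for
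$d\omega=(2\pi)^{-1}\sqrt{4-\alpha^2}\,d\alpha$ on $(-2,2)$, and satisfy
\[
 \alpha U_k=U_{k+1}+U_{k-1},\qquad U_k^2=U_0+U_2+\dots+U_{2k}.
\]
From \eqref{eq:P}, $\eta_{k-1}=(U_k(\alpha)-U_k(\beta))/(\alpha-\beta)$. With
$\mu=\alpha\beta$ and $\nu=(\alpha+\beta)^2$, we take
\begin{gather*}
 d\rho=\frac1{440}(\alpha-\beta)^4(4-\alpha^2)(4-\beta^2)\,Q\,
 d\omega(\alpha)\,d\omega(\beta),\\
 Q=4-26\mu-16\mu^2-11\mu^3+(12-2\mu+11\mu^2)\nu-2\nu^2.
\end{gather*}

\noindent{\it Positivity.} We have $\nu-4\mu=(\alpha-\beta)^2$ and
$(4+\mu)^2-4\nu=(4-\alpha^2)(4-\beta^2)$. So
$\max(0,4\mu)\le\nu\le(4+\mu)^2/4$. Since $Q$ is concave in $\nu$, it suffices
to check the endpoints. For $\nu=0$ and $\mu\le0$,
\[
 Q=4-\mu\,(26+16\mu+11\mu^2)>0.
\]
For $\nu=4\mu\ge0$,
\[
 Q=4+22\mu-56\mu^2+33\mu^3=(4-2\mu)+\mu\,(24-56\mu+33\mu^2).
\]
The second expression is positive for $\mu\le2$, and the first for $\mu\ge2$.
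For $\mu=2y$ and $\nu=(2+y)^2$,
\begin{align*}
 Q&=20-84y+60y^2+68y^3+42y^4\\
 &=(6y^2+5y-3)^2+y^2(6y^2+8y+3)+(68y^2-54y+11)>0.
\end{align*}
In these formulas, each quadratic in parentheses which is not squared has
negative discriminant.

\medskip
\noindent{\it Moments.} Write $f_m=(4-\alpha^2)\alpha^m=\sum_kf_{m,k}U_k$. The
recurrence gives
\begin{align*}
 f_0&=3U_0-U_2,& f_1&=2U_1-U_3,\\
 f_2&=2U_0+U_2-U_4,& f_3&=3U_1-U_5,\\
 f_4&=3U_0+3U_2-U_4-U_6,& f_5&=6U_1+2U_3-2U_5-U_7,\\
 f_6&=6U_0+8U_2-3U_6-U_8.
\end{align*}
Put $S_{m,k}=\int U_k^2f_m\,d\omega=\sum_{j=0}^kf_{m,2j}$, and
\begin{align*}
 [m,n]&=\frac12\iint\bigl(U_k(\alpha)-U_k(\beta)\bigr)^2
 f_m(\alpha)f_n(\beta)\,d\omega\,d\omega\\
 &=\frac12\bigl(f_{m,0}S_{n,k}+f_{n,0}S_{m,k}\bigr)-f_{m,k}f_{n,k}.
\end{align*}
For a polynomial $H$ in $\mu$ and $\nu$, let
\[
 J_k(H)=\frac14\iint\bigl(U_k(\alpha)-U_k(\beta)\bigr)^2(\alpha-\beta)^2
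 (4-\alpha^2)(4-\beta^2)\,H\,d\omega\,d\omega.
\]
Expanding $(\alpha-\beta)^2H$, we find
\begin{gather*}
 J_k(\mu^i)=[i+2,i]-[i+1,i+1],\qquad J_k(\mu^i\nu)=[i+4,i]-[i+2,i+2],\\
 J_k(\nu^2)=[6,0]+2[5,1]-[4,2]-2[3,3].
\end{gather*}
The values of $J_k(H)$ are as follows.
\[
\begin{array}{c|rrrrrrr}
 H&k=1&2&3&4&5&6&k\ge7\\ \hline
 1&21/2&6&6&5&5&5&5\\
 \mu&-12&-3&-4&-3&-4&-4&-4\\
 \mu^2&39/2&5&7&6&8&7&7\\
 \mu^3&-36&-6&-12&-11&-14&-11&-12\\
 \nu&6&21/2&5&6&5&5&5\\
 \mu\nu&-3&0&2&0&1&0&0\\
 \mu^2\nu&5&6&5&5&4&5&4\\
 \nu^2&21/2&30&39/2&15&16&14&14\\ \hline
 Q&550&220&220&220&220&220&220
\end{array}
\]
Since $\int\eta_{k-1}^2\,d\rho=J_k(Q)/110$, the last row gives
\eqref{eq:moments}.

\begin{thebibliography}{99}

\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu, Lifting, degree, and
distributional Jacobian revisited, {\it Comm. Pure Appl. Math.} {\bf 58}
(2005), 529--551.

\bibitem{Br} H. Brezis, Some of my favorite open problems, {\it Rend. Lincei
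Mat. Appl.} {\bf 34} (2023), 307--335.

\bibitem{BL} H. Brezis and E. Lieb, A relation between pointwise convergence of
functions and convergence of functionals, {\it Proc. Amer. Math. Soc.} {\bf 88}
(1983), 486--490.

\bibitem{BM} H. Brezis and P. Mironescu, {\it Sobolev Maps to the Circle},
Birkh\"auser, 2021.

\bibitem{BN} H. Brezis and L. Nirenberg, Degree theory and BMO, Parts I and II,
{\it Selecta Math.} {\bf 1} (1995), 197--263, and {\bf 2} (1996), 309--368.

\bibitem{Du} P. Duren, {\it Harmonic Mappings in the Plane}, Cambridge
University Press, 2004.

\bibitem{GJ} J. Garnett and P. Jones, BMO from dyadic BMO, {\it Pacific J.
Math.} {\bf 99} (1982), 351--371.

\bibitem{KM} T. Kostrzewa and K. Mazowiecka, Existence of minimal maps of
degree one in $W^{1/p,p}(S^1,S^1)$ for $p\in[p',2]$, where
$p'\approx1.13924$, arXiv:2508.00529.

\bibitem{MRZ} A. Majumdar, J.\,M. Robbins and M. Zyskin, Elastic energy for
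reflection-symmetric topologies, {\it J. Phys. A} {\bf 39} (2006), 2673--2687.

\bibitem{MMS} D. Martino, K. Mazowiecka and A. Schikorra, On minimizing
$W^{s,1/s}$-maps between circles, preprint.

\bibitem{MS} K. Mazowiecka and A. Schikorra, Minimal $W^{s,n/s}$-harmonic maps
in homotopy classes, {\it J. London Math. Soc.} {\bf 108} (2023), 742--836.

\bibitem{Mi} P. Mironescu, Profile decomposition and phase control for
circle-valued maps in one dimension, {\it C. R. Math. Acad. Sci. Paris}
{\bf 353} (2015), 1087--1092.

\bibitem{Ng} H.-M. Nguyen, Optimal constant in a new estimate for the degree,
{\it J. Anal. Math.} {\bf 101} (2007), 367--395.

\bibitem{Pe} S. Petermichl, Dyadic shifts and a logarithmic estimate for Hankel
operators with matrix symbol, {\it C. R. Acad. Sci. Paris S\'er. I} {\bf 330}
(2000), 455--460.

\end{thebibliography}

\end{document}
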